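\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=black]{hyperref}

\newtheorem{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\res}{\mathbin\upharpoonright}
\newcommand{\s}{\subseteq}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\psp}{\mathsf{PSP}}
\newcommand{\bp}{\mathsf{BP}}
\newcommand{\fa}{\mathsf{FA}}
\newcommand{\vU}{\vec{\mathcal U}}
\newcommand{\UBP}{\vU\text{-}\bp}
\newcommand{\LP}{L(\mathcal P(\kappa))}
\newcommand{\bH}{\mathbf H}
\newcommand{\bR}{\mathbf R}
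\newcommand{\bQ}{\mathbf Q}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\PP}{\mathbb P}
\newcommand{\pr}{\mathrm p}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\title[The Baire property and generic absoluteness]{The Baire property and generic absoluteness at singular cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that large cardinals imply, with no forcing, the Baire property for definable sets at singular cardinals. If $\kappa$ is a strong limit of countable cofinality and some $\delta<\kappa$ is $\kappa$-supercompact, then the sets in $\LP$ have the $\vU$-Baire Property for every $\vU$, as well as the $\kappa$-Perfect Set Property. This degree of supercompactness is optimal. If $\delta$ is supercompact, then these sets are universally $\kappa$-Baire and $\Sigma$-Prikry forcing at $\kappa$ cannot change the theory of $\LP$. This improves a consistency theorem of Dimonte, Poveda and Thei \cite{DPT}.
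\end{abstract}
\maketitle

\section{Introduction}

The \emph{Baire Property} ($\bp$) and the \emph{Perfect Set Property} ($\psp$) are two standard tests of good behaviour for a set of reals. Analytic sets pass both, while the Axiom of Choice produces sets that pass neither. Between these extremes lie the sets in $L(\mathbb R)$, about which there are two classical theorems. The first is a consistency result: Solovay \cite{Sol70} showed that these sets are regular once an inaccessible cardinal has been collapsed to $\omega_1$. The second is an implication: Shelah and Woodin \cite{SW}, building on \cite{FMS}, showed that in the presence of a supercompact cardinal they are regular already. In that case $L(\mathbb R)$ has the same theory as a Solovay model, and its sets of reals are projections of weakly homogeneous trees \cite{Woo88} and are universally Baire \cite{FMW}.

\smallskip

If $\kappa$ is a singular strong limit cardinal of countable cofinality, the counterpart of $L(\mathbb R)$ is $\LP$. This model equals $L(V_{\kappa+1})$ whenever $\kappa=\beth_\kappa$, for instance when $\kappa$ is a limit of measurable cardinals. Its regularity properties were first studied under the axiom $I_0(\kappa)$, which yields the $\kappa$-$\psp$ by work of Woodin \cite{Woo11}, Shi \cite{Shi} and Cramer \cite{Cra}. The counterpart of the $\bp$ is the $\UBP$ of Dimonte, Motto Ros and Shi, where $\vU$ is a sequence of normal measures on cardinals converging to $\kappa$. Dimonte, Iannella and L\"ucke \cite{DIL} derived it from $I_0(\kappa)$ for the $\kappa$-projective sets.

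\smallskip

The singular version of Solovay's theorem is due to Dimonte, Poveda and Thei \cite{DPT}. They assume that $\kappa$ is the limit of $\omega$ many ${<}\lambda$-supercompact cardinals, with $\lambda>\kappa$ inaccessible, and build a $\Sigma$-Prikry extension in which the sets in $L(V_{\kappa+1})$ have the $\kappa$-$\psp$ and, for a certain $\vU$, the $\UBP$. For the $\kappa$-$\psp$ alone they need one such cardinal. Poveda and Thei \cite{PT} later established the complete Ramsey property in the same extension, and Straffelini and Thei \cite{ST} found elementary embeddings between models of this kind.

\smallskip

This paper supplies the singular version of the second theorem.

\begin{mainthm}\label{main1}
Suppose that $\kappa$ is a strong limit cardinal with $\cf(\kappa)=\omega$ and that some $\delta<\kappa$ is $\kappa$-supercompact.
\begin{enumerate}
\item Let $\vU$ be any sequence of normal measures on cardinals $\kappa_0<\kappa_1<\cdots$ with limit $\kappa$. Then every subset of $\prod_{n<\omega}\kappa_n$ in $\LP$ has the $\UBP$, and is even completely $\vU$-Ramsey.
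\item Every subset of ${}^\omega\kappa$ in $\LP$ has the $\kappa$-$\psp$.
\end{enumerate}
\end{mainthm}

Thus the conclusion of \cite[Main Theorem~2]{DPT} is true in the ground model, and for all $\vU$. One of the $\omega$ partially supercompact cardinals suffices, and the inaccessible is not needed. The conclusion of \cite[Main Theorem~1]{DPT} is also true in the ground model, at the first fixed point of the $\beth$-function above the given partially supercompact cardinal. The hypothesis of Main Theorem~\ref{main1} cannot be weakened to ${<}\kappa$-supercompactness (Remark~\ref{optimal}). Combined with Cramer's reflection theorem, it also extends the result of \cite{DIL} under $I_0(\kappa)$ to all sets in $L(V_{\kappa+1})$ (Corollary~\ref{I0}).

\smallskip

The second theorem shows that neither the topology nor the forcing used in \cite{DPT} plays a special role. It makes no mention of measurable cardinals, so it applies to cardinals such as $\beth_{\delta+\omega}$.

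\begin{mainthm}\label{main2}
Suppose that $\kappa$ is a strong limit cardinal with $\cf(\kappa)=\omega$ and that some $\delta<\kappa$ is supercompact.
\begin{enumerate}
\item Every $A\s{}^\omega\kappa$ in $\LP$ is \emph{universally $\kappa$-Baire}: for every topological space $Y$ and every continuous $f\colon Y\to{}^\omega\kappa$, the set $f^{-1}[A]$ has the $\kappa$-Baire property in $Y$.
\item Let $\PP$ be a $\Sigma$-Prikry forcing with $\sup(\Sigma)=\kappa$ or, more generally, a poset that satisfies the forcing axiom for $\kappa$ many dense sets below each condition. If $G\s\PP$ is generic, then there is an elementary embedding
$$\LP^V\longrightarrow\LP^{V[G]}$$
that fixes every subset of $\kappa$.
\end{enumerate}
\end{mainthm}

In particular, if one of the partially supercompact cardinals is fully supercompact, then every first-order statement that holds in the $L(V_{\kappa+1})$ of the extension in \cite[\S4.2]{DPT} holds in the true $L(V_{\kappa+1})$.

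\smallskip

Both theorems come from a representation of the sets in $\LP$ by weakly homogeneous trees with only $\kappa$ many measures. Representations of this kind go back, in the singular setting, to Woodin's $\mathbb U(j)$-representations \cite{Woo11}; see also \cite{DM}. The construction below uses Magidor's small embeddings \cite{Mag} and Woodin's device of moving a small family of measures by an elementary embedding in order to make them highly complete. The passage from the trees to the regularity properties adapts classical arguments of Martin and Solovay \cite{MS}, Mansfield \cite{Man}, and Feng, Magidor and Woodin \cite{FMW}.

\smallskip

Section~\ref{prelim} gathers the background. The trees are constructed in \S\ref{toolbox}. In \S\ref{applications} we deduce the two main theorems and record two strengthenings that we have not been able to prove.

\section{Preliminaries and notations}\label{prelim}

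We work in $\zfc$ and follow \cite{Kan} for large cardinals.

\begin{setup}
$\kappa$ is an uncountable strong limit cardinal with $\cf(\kappa)=\omega$, and $\langle\nu_n\mid n<\omega\rangle$ is an increasing sequence of uncountable regular cardinals with limit $\kappa$. We put
$$\bH:=H_\kappa,\qquad \bH_n:=H_{\nu_n},\qquad \bR:={}^\omega\bH,\qquad \bQ:=H_{\kappa^+}.$$
\end{setup}

Then $|\bH|=\kappa$, the set $\bH$ is closed under power sets, ${}^\omega\kappa\s\bR\s\bQ$, and $\LP=L(\bQ)$. Finite powers of $\bR$ are identified with subsets of $\bR$ coordinatewise.

Every subset of $\bH$ has the form $\bigcup_n x(n)$ for some $x\in\bR$. If this union is a well-founded relation on $\kappa$, let $c(x)$ be the image of $0$ under its Mostowski collapse; otherwise let $c(x):=\emptyset$. This defines a surjection $c\colon\bR\to\bQ$, and the definition is absolute for transitive models of $\zfc^-$.

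\subsection{Regularity properties}
The following notions are reviewed in \cite[\S2.3]{DPT}. A set $A\s{}^\omega\kappa$ has the \emph{$\kappa$-$\psp$} if $|A|\le\kappa$ or $A$ contains a closed homeomorphic copy of $\prod_n\nu_n$ (equivalently, of ${}^\kappa2$). A subset of a topological space is \emph{$\kappa$-meager} if it is a union of $\kappa$ many nowhere dense sets. It has the \emph{$\kappa$-Baire property} if it differs from an open set by a $\kappa$-meager set.

Let $\vU=\langle\mathcal U_n\mid n<\omega\rangle$ be normal measures on cardinals $\kappa_0<\kappa_1<\cdots$ with limit $\kappa$. A condition $p$ in the diagonal Prikry forcing $\PP(\vU)$ consists of a stem $s\in\prod_{n<\ell(p)}\kappa_n$ and sets $A^p_n\in\mathcal U_n$ for $n\ge\ell(p)$. Put
$$\textstyle N_p:=\{x\in\prod_n\kappa_n\mid s\s x\ \wedge\ \forall n\ge\ell(p)\ x(n)\in A^p_n\}.$$
We write $q\le p$ if $N_q\s N_p$, and $q\le^*p$ if in addition the stems agree.\footnote{In \cite{DPT} the stems are required to be increasing. This amounts to passing to an open subspace and does not affect the results.} A set has the \emph{$\UBP$} if it has the $\kappa$-Baire property in the topology generated by the sets $N_p$.

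As in \cite{PT}, a set $A$ is \emph{completely $\vU$-Ramsey} if for every $p$ there is $q\le^*p$ such that $N_q\s A$ or $N_q\cap A=\emptyset$. Such a set has nowhere dense boundary, so it has the $\UBP$.

\subsection{Forcing axioms and $\Sigma$-Prikry forcing}
Let $\fa_\kappa(\PP)$ say that for every $p\in\PP$ and every family of $\kappa$ many dense sets, some filter contains $p$ and meets them all.

We need three features of a $\Sigma$-Prikry poset with $\sup(\Sigma)=\kappa$; see \cite{PRS} or \cite[\S2.2]{DPT}. First, every condition has extensions of arbitrarily large length. Second, for each $\nu<\kappa$ and all large $m$, the conditions of length $m$ have a dense $\nu^+$-closed subposet. Third, the \emph{strong Prikry property} holds: if $D$ is dense open, then every $p$ has an extension of the same length all of whose sufficiently long extensions belong to $D$. The poset $\PP(\vU)$ has these features, and each statement of its forcing language is decided by a $\le^*$-extension of any given condition \cite{Git}.

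\begin{lemma}\label{FA}\hfill
\begin{enumerate}
\item If $\PP$ is $\Sigma$-Prikry and $\sup(\Sigma)=\kappa$, then $\fa_\kappa(\PP)$ holds.
\item If $\fa_\kappa(\PP)$ holds, then forcing with $\PP$ does not change $\bH$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is the argument behind the Interpolation Lemma of \cite{DPT}. Let $p\in\PP$ and let $D_\xi$ be dense open for $\xi<\kappa$. The three features yield conditions $p\ge p_0\ge p_1\ge\cdots$ of increasing length such that, for each $\xi<\nu_n$, all sufficiently long extensions of $p_n$ lie in $D_\xi$. They generate the required filter.

(2) Suppose that $p$ forces $\dot a$ to be a new subset of some $\gamma<\kappa$. As $2^{|\gamma|}<\kappa$, there is a filter containing $p$ that decides each statement $\xi\in\dot a$ and, for each $b\s\gamma$, forces a specific ordinal into $\dot a\mathbin\triangle\check b$. The set read off from this filter differs from every $b\s\gamma$, which is absurd.
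\end{proof}

\subsection{Sharps}
For a transitive set $Q$, we regard $Q^\#$ as the theory in $L(Q)$, with constants for $Q$ and its members, of an increasing $\omega$-sequence of Silver indiscernibles. Every element of $L(Q)$ is then definable from indiscernibles and members of $Q\cup\{Q\}$.

\begin{fact}[see \cite{Sol78}]\label{sharps}
If there is a measurable cardinal above $|Q|$, then $Q^\#$ exists. A theory is equal to $Q^\#$ if and only if:
\begin{enumerate}
\item it meets the syntactic requirements on a remarkable Ehrenfeucht--Mostowski blueprint over $Q$, including the witness condition; and
\item for each $\alpha<\omega_1$, the model that it generates from $\alpha$ indiscernibles is well-founded.
\end{enumerate}
\end{fact}

We shall use two consequences. First, a transitive model of $\zfc^-$ that includes $H_{\omega_2}$ and believes some theory to be $Q^\#$ is right. Second, since $\bQ$ is closed under $\omega$-sequences, ``$S=\bQ^\#$'' is a first-order property of the structure $\langle\bQ,\in,S\rangle$.

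When $\bQ^\#$ exists, let $\Delta(\kappa)$ be the family of subsets of $\bR$ that are definable with parameters over $\langle\bQ,\in,\bQ^\#\rangle$. It contains every subset of $\bR$ that belongs to $\LP$.

\subsection{Weakly homogeneous trees}
Let $T$ be a tree on $\bH\times Z$. For $s\in{}^{<\omega}\bH$ put $T_s:=\{u\mid\langle s,u\rangle\in T\}$, and for $x\in\bR$ put $T_x:=\bigcup_nT_{x\res n}$. The projection $\pr[T]$ is the set of $x$ such that $T_x$ has an infinite branch.

A \emph{tower} is a sequence $\langle\rho_n\mid 1\le n<\omega\rangle$ in which $\rho_n$ is an ultrafilter concentrating on ${}^nZ$ and $\rho_{n+1}$ projects to $\rho_n$ under restriction. It is \emph{countably complete} if for any sets $E_n\in\rho_n$ there is $b\in{}^\omega Z$ with $b\res n\in E_n$ for all $n$.

\begin{definition}
$T$ is \emph{$\lambda$-weakly homogeneous} if there is a set $\mathcal M$ of at most $\kappa$ many $\lambda$-complete ultrafilters on ${}^{<\omega}Z$ with the following property: for every $x\in\pr[T]$ there is a countably complete tower of members $\rho_n$ of $\mathcal M$ such that $T_{x\res n}\in\rho_n$ for all $n$. The projection of such a tree is also called \emph{$\lambda$-weakly homogeneous}.
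\end{definition}

\begin{remark}\label{closure}
Let $T$ be a $\lambda$-weakly homogeneous tree on $(\bH\times\bH)\times Z$. Fixing the second coordinate to be some $y\in\bR$ gives a $\lambda$-weakly homogeneous tree with the same $\mathcal M$. Moreover, $T$ is $\lambda$-weakly homogeneous as a tree on $\bH\times(\bH\times Z)$: take the products of members of $\mathcal M$ with principal ultrafilters on ${}^{<\omega}\bH$. One may also add dummy coordinates to $T$. Finally, every tree on $\bH$ is $\lambda$-weakly homogeneous, with $Z$ a singleton.
\end{remark}

\section{The supercompactness tool box}\label{toolbox}

\begin{setup}\label{setupj}
$j\colon V\to M$ is an elementary embedding such that $\delta:=\crit(j)<\kappa<j(\delta)$ and $M$ is closed under $2^\kappa$-sequences. We assume that $\delta<\nu_0$.
\end{setup}

If $\delta<\kappa$ is $\kappa$-supercompact, then the ultrapower by a normal fine measure on $\mathcal P_\delta(\kappa)$ is such an embedding. Indeed, $j``({}^\omega\kappa)={}^\omega(j``\kappa)$ belongs to the ultrapower, and $\kappa^\omega=2^\kappa$. Since $j(\delta)$ is measurable in $M$, we have $2^\kappa<j(\delta)$, and $\bQ^\#$ exists in $M$ and hence in $V$.

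\smallskip

The plan is as follows. A branch of the tree for a set $A$ will describe an elementary chain of small structures, the first of which believes that a copy of $x$ belongs to $A$. This chain is interleaved with a second chain that is fixed in advance. The connecting maps are defined only on the respective versions of $\bH$ and are revealed one bounded piece at a time, which keeps the number of measures small. The two chains have the same version of $\bQ$ in the limit, so they must agree about $A$.

\subsection{The interleaving lemma}
Fix a transitive $\fA\prec H_{(2^\kappa)^+}$ of size $2^\kappa$ that contains $\bQ$ and $\bQ^\#$ and is closed under $\kappa$-sequences. We give $\fA$ constants for $\delta$, $\kappa$, $\langle\nu_n\mid n<\omega\rangle$ and $\bQ^\#$. If $\fB\equiv\fA$, a superscript $\fB$ denotes the version of an object in $\fB$.

\begin{definition}
A structure $\fB$ is \emph{full} if it is transitive, $\fB\equiv\fA$, and $\bQ^{\fB}$ is the true $H_{\bar\kappa^+}$, where $\bar\kappa=\kappa^{\fB}$.
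\end{definition}

In that case $\bar\kappa$ is a strong limit cardinal of countable cofinality, $\bH^\fB=H_{\bar\kappa}$, and $\fB$ contains every $\omega$-sequence from $\bH^\fB$. The sharp named in $\fB$ is the true sharp of $\bQ^\fB$.

\begin{lemma}[Interleaving]\label{interleaving}
Let $A\s\bR$ be definable without parameters over $\langle\bQ,\in,\bQ^\#\rangle$. For $k<\omega$ let
$$i_k\colon\fA_k\to\fA_{k+1}\qquad\text{and}\qquad f_{k+1}\colon\fB_k\to\fB_{k+1}$$
be elementary embeddings between full structures, and assume that both chains have well-founded direct limits. Suppose that
$$e_k\colon\bH^{\fA_k}\to\bH^{\fB_k}\qquad\text{and}\qquad\sigma_k\colon\bH^{\fB_k}\to\bH^{\fA_{k+1}}$$
are embeddings of $\in$-structures with $\sigma_k\circ e_k\s i_k$ and $e_{k+1}\circ\sigma_k\s f_{k+1}$. Then for every $x\in\bR^{\fA_0}$,
$$x\in A^{\fA_0}\iff e_0\circ x\in A^{\fB_0}.$$
\end{lemma}
\begin{proof}
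Let $a_k\colon\fA_k\to N$ and $b_k\colon\fB_k\to N'$ be the maps into the transitive direct limits. Both $\bH^N$ and $\bH^{N'}$ are direct limits of the system
$$\bH^{\fA_0}\xrightarrow{e_0}\bH^{\fB_0}\xrightarrow{\sigma_0}\bH^{\fA_1}\xrightarrow{e_1}\bH^{\fB_1}\xrightarrow{\sigma_1}\cdots.$$
Being transitive, they are equal. Moreover $b_k\circ e_k\s a_k$ and $a_{k+1}\circ\sigma_k\s b_k$.

If $y\in\bR^{\fA_k}$, then $e_k\circ y\in\fB_k$ by fullness, and
\begin{equation}\label{same}
a_k(y)=a_k\circ y=b_k\circ e_k\circ y=b_k(e_k\circ y).
\end{equation}
Hence $\bR^N\s\bR^{N'}$. The same argument with $\sigma_k$ gives the reverse inclusion. Applying the coding map $c$, we get $\bQ^N=\bQ^{N'}$. By Fact~\ref{sharps} the two models name the same sharp, so $A^N=A^{N'}$. The lemma now follows from \eqref{same} and the elementarity of $a_0$ and $b_0$.
\end{proof}

\subsection{Requests and their types}
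For $X\prec\fA$ let $\pi_X\colon\fB_X\to\fA$ be the inverse of the transitive collapse. Define
$$\mathcal X:=\{X\prec\fA\mid |X|<\delta,\ X\cap\delta\in\delta\text{ and }\fB_X\text{ is full}\}.$$
The collapse of $j``\fA$ is $\fA$, which is full in $M$, so $j``\fA\in j(\mathcal X)$. Therefore
$$\mu:=\{E\s\mathcal X\mid j``\fA\in j(E)\}$$
is a fine $\delta$-complete ultrafilter on $\mathcal X$.

A \emph{request} is a function $r$ with $\dom(r)\in V_\delta$ and $\ran(r)\s\fA$. Every request belongs to $\fA$, and $\ran(r)\s X$ for $\mu$-almost all $X$. Note that $\pi_X$ is itself a request when $X\in\mathcal X$. This is what allows the following recursion.

\begin{definition}
We define ultrafilters $t_n(r)$ by recursion on $n$, simultaneously for all requests $r$. Let $t_0(r)$ be the ultrafilter on $V_\delta$ that is the image of $\mu$ under
$$X\mapsto\langle\fB_X,\ \pi_X^{-1}\circ r\rangle.$$
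Given $t_0,\dots,t_n$, and $X\in\mathcal X$ with $\ran(r)\s X$, put
$$p_n(r,X):=\big\langle\fB_X,\ \ \pi_X^{-1}\circ r,\ \ \pi_X\res\bH_n^{\fB_X},\ \ \langle t_0(\pi_X),\dots,t_n(\pi_X)\rangle\big\rangle.$$
Let $P_n$ be the set of all values of $p_n$. Let $t_{n+1}(r)$ be the ultrafilter on $P_n$ that is the image of $\mu$ under $X\mapsto p_n(r,X)$. We call $t_n(r)$ the \emph{$n$-type} of $r$ and write $W_n$ for the set of all $n$-types.
\end{definition}

Since $\bH$ contains $V_\delta$ and each $\bH_n$, and is closed under products and power sets, induction shows that $P_n,W_n\in\bH$. So there are at most $\kappa$ many types, although there are $2^\kappa$ many requests.

For $u\in P_n$ we denote the first three entries by $\fB_u$, $f_u$ and $\sigma_u$, and the last of the listed types by $\tau_u$. Thus $\tau_u\in W_n$. For $u\in P_{n+1}$ let $u^-\in P_n$ be obtained by restricting $\sigma_u$ to $\bH_n^{\fB_u}$ and deleting $\tau_u$.

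Say that $\langle\fC,g\rangle$ \emph{copies} $r$ if $\fC$ is a transitive structure, $g\colon\dom(r)\to\fC$, and each tuple $g(\vec d)$ satisfies in $\fC$ the same formulas as $r(\vec d)$ does in $\fA$.

\begin{lemma}\label{types}
Let $r$ be a request and $n<\omega$.
\begin{enumerate}
\item\label{t1} The map $u\mapsto u^-$ projects $t_{n+2}(r)$ to $t_{n+1}(r)$.
\item\label{t2} For $t_1(r)$-almost all $u$, the map $\langle\fC,g\rangle\mapsto\langle\fC,g\circ f_u\rangle$ projects $\tau_u$ to $t_0(r)$.
\item\label{t3} If $a\in\bH_n$, then $a\in\ran(\sigma_u)$ for $t_{n+1}(r)$-almost all $u$.
\item\label{t4} For $t_{n+1}(r)$-almost all $u$, the pair $\langle\fB_u,f_u\rangle$ copies $r$, and $\sigma_u(f_u(d))=r(d)$ whenever $r(d)\in\bH_n$. Also, $t_0(r)$-almost all pairs copy $r$.
\item\label{t5} If $E_m\in t_{m+1}(r)$ for all $m<\omega$, then there is $X\in\mathcal X$ such that $\ran(r)\s X$ and $p_m(r,X)\in E_m$ for all $m$.
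\end{enumerate}
\end{lemma}
\begin{proof}
Clauses \eqref{t1} and \eqref{t4} are immediate from the definitions. Clause \eqref{t3} holds because $\mu$ is fine, and \eqref{t5} because $\mu$ is countably complete. For \eqref{t2} let $u=p_0(r,X)$. Then $\tau_u=t_0(\pi_X)$, and for all $X'\supseteq X$ in $\mathcal X$ we have $(\pi_{X'}^{-1}\circ\pi_X)\circ f_u=\pi_{X'}^{-1}\circ r$.
\end{proof}

Let $\fA^+$ be the expansion of $\fA$ by predicates for the satisfaction relation of $\fA$, for $\mathcal X$, and for the function $\langle n,r\rangle\mapsto t_n(r)$. Then $p_n$, $P_n$ and $W_n$ are definable in $\fA^+$, and Lemma~\ref{types} is a first-order statement about $\fA^+$.

\subsection{The representation theorem}

\begin{theorem}[Representation]\label{representation}
Let $Y\in\mathcal X$ be elementary in $\fA^+$ and let $\bar\kappa:=\kappa^{\fB_Y}$. Then for every $\lambda<\delta$, every set in $\Delta(\bar\kappa)$ is $\lambda$-weakly homogeneous, as witnessed by at most $\bar\kappa$ many ultrafilters.
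\end{theorem}
\begin{proof}
Almost all members of $\mathcal X$ are elementary in $\fA^+$. So we can choose
$$Y=Y_0\s Y_1\s Y_2\s\cdots$$
in $\mathcal X$, all elementary in $\fA^+$, such that $\delta_k:=Y_k\cap\delta$ satisfies $\delta_1>\lambda$ and $\delta_{k+1}>|Y_k|$. Put
$$\fA_k:=\fB_{Y_k},\qquad \pi_k:=\pi_{Y_k},\qquad i_k:=\pi_{k+1}^{-1}\circ\pi_k\colon\fA_k\to\fA_{k+1}.$$
Expand each $\fA_k$ so that $\pi_k$ is elementary into $\fA^+$. Then $i_k$ is elementary for the expansions, and Lemma~\ref{types} holds in each $\fA_k$. A superscript $k$ denotes the version of an object in $\fA_k$.

Both $i_k$ and $\pi_k$ are the identity on $V_{\delta_k}$. By fullness, the types of $\fA_k$ are $\delta_k$-complete ultrafilters in $V$, and the structures $\fB_u$ for $u\in P^k_n$ are full in $V$.

By Remark~\ref{closure} we may ignore parameters. So fix $A\s\bR$ definable without parameters over $\langle\bQ,\in,\bQ^\#\rangle$. We shall represent $A^0$.

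\smallskip

\underline{The tree.} Let $Z_n$ be the set of all tuples
$$z=\langle u_0,\dots,u_n,\fC,g\rangle\qquad\text{with $u_k\in P^{k+1}_{n-k}$ for $k\le n$ and $\fC,g\in V_\delta$.}$$
For $z=\langle u_0,\dots,u_{n+1},\fC,g\rangle\in Z_{n+1}$ put
$$z^-:=\langle u_0^-,\dots,u_n^-,\ \fC,\ g\circ f_{u_{n+1}}\rangle\in Z_n.$$
Given $z\in Z_n$, write $\fB_k,f_k,\sigma_k$ for $\fB_{u_k},f_{u_k},\sigma_{u_k}$. Say that $z$ \emph{fits} a sequence $s\in{}^{n+1}(\bH^0)$ if:
\begin{enumerate}[label=(\alph*)]
\item\label{ca} $f_{k+1}\colon\fB_k\to\fB_{k+1}$ is elementary for $k<n$, $\fC$ is a transitive structure, and $g\colon\fB_n\to\fC$ is elementary;
\item\label{cb} $i_k``\bH^k_{n-k}\s\ran(\sigma_k)$ for $k\le n$;
\item\label{cc} $\sigma_{k+1}\circ f_{k+1}$ and $i_{k+1}\circ\sigma_k$ agree on $\bH^{\fB_k}_{n-k-1}$ for $k<n$;
\item\label{cd} $x^*:=f_0(\omega)$ is defined and belongs to $A^{\fB_0}$, and $\sigma_0(x^*(m))=i_0(s(m))$ whenever $m\le n$ and $s(m)\in\bH^0_n$.
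\end{enumerate}
Let $T$ consist of the empty node and all pairs $\langle s,\langle z_0,\dots,z_n\rangle\rangle$ such that $s\in{}^{n+1}(\bH^0)$, each $z_m\in Z_m$ fits $s\res(m+1)$, and $z_{m+1}^-=z_m$ for $m<n$. Since $z_n$ determines $z_0,\dots,z_{n-1}$, we identify each $z_n\in Z_n$ with the sequence $\langle z_0,\dots,z_n\rangle$ of its projections.

\begin{claim}\label{sound}
$\pr[T]\s A^0$.
\end{claim}
\begin{proof}[Proof of claim]
A branch through $T_x$ gives full structures $\fB_k$ and elementary maps $f_{k+1}\colon\fB_k\to\fB_{k+1}$. It also gives one transitive $\fC$ and elementary maps $g_k\colon\fB_k\to\fC$ with $g_{k+1}\circ f_{k+1}=g_k$. Thus the direct limit of the $\fB_k$ is well-founded. So is that of the $\fA_k$, since it embeds into $\fA$.

For each $k$, the maps $\sigma_k$ that occur along the branch extend one another, and each is a restriction of an elementary embedding. Their union is an embedding of $\in$-structures $\sigma_k\colon\bH^{\fB_k}\to\bH^{k+1}$. By \ref{cb} we may define $e_k:=\sigma_k^{-1}\circ(i_k\res\bH^k)$. Then $\sigma_k\circ e_k\s i_k$, and \ref{cc} gives $e_{k+1}\circ\sigma_k\s f_{k+1}$. By \ref{cd}, $e_0\circ x=x^*\in A^{\fB_0}$. Lemma~\ref{interleaving} now yields $x\in A^0$.
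\end{proof}

\underline{The measures.} Write $\forall^\tau$ for ``for $\tau$-almost all''. For $\tau\in W^0_{n+1}$ define an ultrafilter $\rho_\tau$ on $Z_n$ by putting $E\in\rho_\tau$ if and only if
\begin{equation}\label{measure}
\forall^{i_0(\tau)}u_0\ \ \forall^{i_1(\tau_{u_0})}u_1\ \cdots\ \forall^{i_n(\tau_{u_{n-1}})}u_n\ \ \forall^{\pi_{n+1}(\tau_{u_n})}\langle\fC,g\rangle\quad\langle\vec u,\fC,g\rangle\in E.
\end{equation}
To see that this makes sense, note that $\tau_{u_k}\in W^{k+1}_{n-k}$. For $k<n$ its image under $i_{k+1}$ is an ultrafilter on $P^{k+2}_{n-k-1}$. For $k=n$ its image under $\pi_{n+1}$ is an ultrafilter on $V_\delta$. Each $\rho_\tau$ is $\delta_1$-complete, and
$$\mathcal M:=\{\rho_\tau\mid n<\omega,\ \tau\in W^0_{n+1}\}$$
has size at most $|\bH^0|=\bar\kappa$.

Now fix $x\in A^0$. Let $r_x$ be the request of $\fA_0$ with domain $\omega+1$ given by $r_x(m):=x(m)$ and $r_x(\omega):=x$. Let $\rho^x_n$ be $\rho_\tau$ for $\tau=t^0_{n+1}(r_x)$.

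\begin{claim}\label{coherent}
The map $z\mapsto z^-$ projects $\rho^x_{n+1}$ to $\rho^x_n$.
\end{claim}
\begin{proof}[Proof of claim]
We compare the two instances of \eqref{measure} quantifier by quantifier. By Lemma~\ref{types}\eqref{t1} in $\fA_1$, the map $u_0\mapsto u_0^-$ projects $i_0(t^0_{n+2}(r_x))$ to $i_0(t^0_{n+1}(r_x))$.

Let $k\le n$ and $u_k\in P^{k+1}_{n+1-k}$. Then $\tau_{u_k}$ and $\tau_{u_k^-}$ are the $(n+1-k)$-type and the $(n-k)$-type of a single request of $\fA_{k+1}$. If $k<n$, then by Lemma~\ref{types}\eqref{t1} in $\fA_{k+2}$ the map $u_{k+1}\mapsto u_{k+1}^-$ projects $i_{k+1}(\tau_{u_k})$ to $i_{k+1}(\tau_{u_k^-})$.

For $k=n$ use Lemma~\ref{types}\eqref{t2} in $\fA_{n+2}$. For $i_{n+1}(\tau_{u_n})$-almost all $u_{n+1}$, composition with $f_{u_{n+1}}$ projects $\tau_{u_{n+1}}$ to $i_{n+1}(\tau_{u_n^-})$. Apply $\pi_{n+2}$, which fixes $f_{u_{n+1}}\in V_{\delta_{n+2}}$. It follows that composition with $f_{u_{n+1}}$ projects $\pi_{n+2}(\tau_{u_{n+1}})$ to $\pi_{n+1}(\tau_{u_n^-})$. So the last two quantifiers for $\rho^x_{n+1}$ reduce to the last quantifier for $\rho^x_n$.
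\end{proof}

\begin{claim}\label{concentrate}
$T_{x\res(n+1)}\in\rho^x_n$ for all $n<\omega$.
\end{claim}
\begin{proof}[Proof of claim]
By Claim~\ref{coherent} it is enough to show that $\rho^x_n$-almost all $z$ fit $x\res(n+1)$. Clause \ref{cd} is Lemma~\ref{types}\eqref{t4} in $\fA_1$ for the request $i_0(r_x)$. Clause \ref{cb} follows from Lemma~\ref{types}\eqref{t3} in $\fA_{k+1}$, because the ultrafilter that governs $u_k$ is $\delta_{k+1}$-complete and $|\bH^k|<\delta_{k+1}$.

For \ref{ca} and \ref{cc} fix $u_0,\dots,u_k$. By the definition of $P^{k+1}_{n-k}$ there is an elementary embedding $\pi\colon\fB_k\to\fA_{k+1}$ in $\fA_{k+1}$ such that $\sigma_k\s\pi$ and $\tau_{u_k}=t^{k+1}_{n-k}(\pi)$. Suppose that $k<n$. Since $\fB_k\in V_{\delta_{k+1}}$, we have $i_{k+1}(\pi)=i_{k+1}\circ\pi$. So $u_{k+1}$ is governed by the $(n-k)$-type of the elementary map $i_{k+1}\circ\pi$. By Lemma~\ref{types}\eqref{t4} in $\fA_{k+2}$, for almost all $u_{k+1}$ the map $f_{k+1}$ is elementary and \ref{cc} holds. If $k=n$, then $\langle\fC,g\rangle$ is governed by $t_0(\pi_{n+1}\circ\pi)$, so almost all pairs are as required in \ref{ca}.
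\end{proof}

\begin{claim}\label{complete}
The tower $\langle\rho^x_n\mid n<\omega\rangle$ is countably complete.
\end{claim}
\begin{proof}[Proof of claim]
Let $E_n\in\rho^x_n$ for $n<\omega$. Call $\langle u_0,\dots,u_{k-1}\rangle$ \emph{$n$-good} if the statement \eqref{measure} for $E_n$ is true after the first $k$ quantifiers have been replaced by these values. The empty sequence is $n$-good for every $n$.

We choose requests $r_k$ of $\fA_{k+1}$ and sets $X_k\in\mathcal X^{k+1}$ with $\ran(r_k)\s X_k$ such that, putting
$$u^n_k:=p^{k+1}_{n-k}(r_k,X_k),$$
the sequence $\langle u^n_0,\dots,u^n_k\rangle$ is $n$-good for all $n\ge k$. The requests are
$$r_0:=i_0(r_x)\qquad\text{and}\qquad r_{k+1}:=i_{k+1}(\pi_{X_k})=i_{k+1}\circ\pi_{X_k}.$$
Suppose that $X_0,\dots,X_{k-1}$ have been chosen and let $n\ge k$. After $\langle u^n_0,\dots,u^n_{k-1}\rangle$, the next quantifier in \eqref{measure} refers to $t^{k+1}_{n-k+1}(r_k)$. So the set $F_n$ of those $u$ for which $\langle u^n_0,\dots,u^n_{k-1},u\rangle$ is $n$-good belongs to this ultrafilter. By fullness, $\langle F_n\mid n\ge k\rangle\in\fA_{k+1}$. Lemma~\ref{types}\eqref{t5} in $\fA_{k+1}$ then provides $X_k$.

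At the end of the recursion put $r^*_n:=\pi_{n+1}\circ\pi_{X_n}$. Since $\langle u^n_0,\dots,u^n_n\rangle$ is $n$-good, we have $\langle u^n_0,\dots,u^n_n,\fC,g\rangle\in E_n$ for $t_0(r^*_n)$-almost all $\langle\fC,g\rangle$. As $\mu$ is countably complete, there is a single $X\in\mathcal X$ such that for all $n$,
$$z_n:=\langle u^n_0,\dots,u^n_n,\ \fB_X,\ \pi_X^{-1}\circ r^*_n\rangle\in E_n.$$
Clearly $(u^{n+1}_k)^-=u^n_k$ for $k\le n$. Moreover,
$$r^*_{n+1}\circ f_{u^{n+1}_{n+1}}=\pi_{n+2}\circ\pi_{X_{n+1}}\circ\pi_{X_{n+1}}^{-1}\circ i_{n+1}\circ\pi_{X_n}=r^*_n.$$
Hence $z_{n+1}^-=z_n$ for all $n$, as required.
\end{proof}

Claims~\ref{concentrate} and~\ref{complete} show that $x\in\pr[T]$. Together with Claims~\ref{sound} and~\ref{coherent}, they show that $\pr[T]=A^0$ and that $\mathcal M$ witnesses the $\lambda$-weak homogeneity of $T$.
\end{proof}

\begin{cor}\label{inM}
In $M$, every set in $\Delta(\kappa)$ is $\lambda$-weakly homogeneous for every $\lambda<j(\delta)$.
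\end{cor}
\begin{proof}
Theorem~\ref{representation} holds in $M$ for $j(\fA^+)$. Apply it to $Y=j``\fA$, whose transitive collapse is $\fA$.
\end{proof}

\section{Applications}\label{applications}

The models $V$ and $M$ have the same $\bQ$, $\bQ^\#$ and $\Delta(\kappa)$. We may therefore argue in $M$, where Corollary~\ref{inM} is available, and return to $V$ at the end.

\subsection{The Baire property}
Everything in this subsection, and in \S\ref{absoluteness}, rests on the next lemma. It is here that the bound $|\mathcal M|\le\kappa$ is used.

\begin{lemma}\label{dichotomy}
Let $T$ be $\lambda$-weakly homogeneous, let $|\PP|<\lambda$, and let $\dot x$ be a $\PP$-name for an $\omega$-sequence from $\check\bH$. There is a family $\mathcal D$ of at most $\kappa$ many dense open sets such that every filter $g$ meeting all of them decides each value $\dot x(n)$, and the resulting sequence $x_g$ satisfies
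$$x_g\in\pr[T]\iff\exists p\in g\ \ p\Vdash\dot x\in\pr[\check T].$$
\end{lemma}
\begin{proof}
Let $\mathcal M$ witness the weak homogeneity of $T$. A \emph{refutation} of a sequence $x$ is a map $w$ that assigns to each $\rho\in\mathcal M$ a ground model function $w_\rho\colon{}^{<\omega}Z\to\mathrm{Ord}$, subject to the following requirement. Whenever $\rho,\rho'\in\mathcal M$, $T_{x\res(n+1)}\in\rho'$, and $\rho'$ projects to $\rho$ under $u\mapsto u\res n$, we have
\begin{equation}\label{refute}
w_{\rho'}(u)<w_\rho(u\res n)\qquad\text{for $\rho'$-almost all $u$.}
\end{equation}
In the ground model no $x\in\pr[T]$ has a refutation. Otherwise a countably complete tower for $x$ and the sets in \eqref{refute} would produce a descending sequence of ordinals.

Conversely, let $G\s\PP$ be generic and let $x\notin\pr[T]$ in the extension. Let $h$ be the rank function of $T_x$, extended by $0$ to all of ${}^{<\omega}Z$, and fix a name for it. For $p\in\PP$ let $E_p$ be the set of $u$ such that $p$ decides $h(u)$. Given $\rho\in\mathcal M$, the union of those $E_p$ that are not in $\rho$ is not in $\rho$, since $|\PP|<\lambda$. As $\bigcup_{p\in G}E_p={}^{<\omega}Z$, some $p\in G$ has $E_p\in\rho$. So $h$ agrees with a ground model function $w_\rho$ on a set in $\rho$. These functions form a refutation of $x$.

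Let $\dot w$ be a name that is forced to be a branch through $T_{\dot x}$ if there is one, and a refutation of $\dot x$ otherwise. Let $\mathcal D$ consist of the dense open sets that decide the statement $\dot x\in\pr[\check T]$, each value of $\dot x$, and each value of $\dot w$. Then $|\mathcal D|\le\kappa$. A filter $g$ meeting these sets determines $x_g$ and $w_g$. Each requirement on a branch or on a refutation involves only finitely many values of $\dot x$ and $\dot w$, and a single condition in $g$ decides those values. So $w_g$ is a branch through $T_{x_g}$ or a refutation of $x_g$, according to the decision made by $g$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main1}(1)]
Take $j$ as in Setup~\ref{setupj}. The complete Ramsey property is absolute between $M$ and $V$, so we work in $M$. Let $A\s\prod_n\kappa_n$ belong to $\LP$. By Corollary~\ref{inM}, $A=\pr[T]$ for a $(2^\kappa)^+$-weakly homogeneous tree $T$. Apply Lemma~\ref{dichotomy} to $\PP(\vU)$ and the name $\dot x$ for the Prikry sequence, obtaining sets $D_\xi$ for $\xi<\kappa$. For each $\xi$ and each stem $s$, use the strong Prikry property to fix a condition $p_{\xi,s}$ with stem $s$ all of whose sufficiently long extensions lie in $D_\xi$.

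Given $p$, choose $q\le^*p$ that decides $\dot x\in\pr[\check T]$. Shrink its measure one sets so that, for all $n\ge\ell(q)$,
$$A^q_n\s A_n^{p_{\xi,s}}\qquad\text{whenever $0<|s|\le n$ and $\xi<\kappa_{|s|-1}$.}$$
This is possible because fewer than $\kappa_n$ pairs $\langle\xi,s\rangle$ are involved at level $n$.

Let $x\in N_q$ and consider the filter $g:=\{p'\mid x\in N_{p'}\}$. Given $\xi<\kappa$, take $n>\ell(q)$ with $\xi<\kappa_{n-1}$. Then $p_{\xi,x\res n}\in g$, and $g$ contains arbitrarily long extensions of this condition, so $g$ meets $D_\xi$. Clearly $x_g=x$ and $q\in g$. By Lemma~\ref{dichotomy}, $x\in A$ if and only if $q\Vdash\dot x\in\pr[\check T]$. Hence $N_q\s A$ or $N_q\cap A=\emptyset$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main2}(1)]
We may assume that the points of $Y$ are ordinals. Let $\PP$ be the poset of non-empty open subsets of $Y$, and let $\lambda$ be a cardinal above $2^\kappa$ and $2^{|Y|}$. Choose $j$ as in Setup~\ref{setupj} with $j(\delta)>\lambda$ and ${}^\lambda M\s M$, and work in $M$. Write $A=\pr[T]$ with $T$ a $\lambda$-weakly homogeneous tree.

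Let $\dot x$ be the name such that each non-empty set $\{y\in Y\mid f(y)(n)=\beta\}$ forces $\dot x(n)=\beta$. Let $\mathcal D$ be given by Lemma~\ref{dichotomy}, and let $O$ be the union of all conditions that force $\dot x\in\pr[\check T]$. For $D\in\mathcal D$ the set $\bigcup D$ is dense open in $Y$. If $y$ lies in all of these sets, then the filter $g$ of its open neighbourhoods meets every $D\in\mathcal D$, and $x_g=f(y)$. So $f(y)\in A$ if and only if $y\in O$. Thus $f^{-1}[A]\mathbin\triangle O$ is $\kappa$-meager in $M$, and the same nowhere dense sets witness this in $V$.
\end{proof}

\subsection{The perfect set property}

\begin{proof}[Proof of Main Theorem~\ref{main1}(2)]
The $\kappa$-$\psp$ is absolute between $M$ and $V$, so again we work in $M$. Let $A=\pr[T]\s{}^\omega\kappa$, where $T$ is $(2^\kappa)^+$-weakly homogeneous as witnessed by $\mathcal M$.

For a subtree $T'\s T$ and a node $\langle s,u\rangle\in T'$, let $B(T',s,u)$ be the tree of first coordinates of those nodes of $T'$ that are comparable with $\langle s,u\rangle$. Put $T^0:=T$, take intersections at limit stages, and let
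$$T^{\alpha+1}:=\{\langle s,u\rangle\in T^\alpha\mid |B(T^\alpha,s,u)|=\kappa\}.$$
Let $T^\infty$ be the eventual value.

Suppose that $T^\infty\ne\emptyset$. For each $n$, every node of $T^\infty$ has $\nu_n$ many extensions in $T^\infty$ that have a common length and pairwise distinct first coordinates. Choosing such extensions recursively gives a homeomorphism of $\prod_n\nu_n$ onto a closed subset of ${}^\omega\kappa$ contained in $A$.

Suppose that $T^\infty=\emptyset$. For $\langle s,u\rangle\in T$ let $\alpha(s,u)$ be the last $\alpha$ with $\langle s,u\rangle\in T^\alpha$, and put $B(s,u):=B(T^{\alpha(s,u)},s,u)$. This tree has size less than $\kappa$, so it has fewer than $\kappa$ branches. If $\rho\in\mathcal M$ and $T_s\in\rho$, then by completeness $B(s,u)$ takes a constant value $B_{s,\rho}$ for $\rho$-almost all $u$.

Let $x\in A$, with tower $\langle\rho_n\mid 1\le n<\omega\rangle$. There is a branch $b$ through $T_x$ such that $B(x\res n,b\res n)=B_{x\res n,\rho_n}$ for all $n\ge1$. The ordinals $\alpha(x\res n,b\res n)$ do not increase, so they are constant from some $n$ on. For that $n$, the sequence $x$ is a branch through $B_{x\res n,\rho_n}$. There are at most $\kappa$ many trees $B_{s,\rho}$, and therefore $|A|\le\kappa$.
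\end{proof}

\subsection{Generic absoluteness}\label{absoluteness}

\begin{lemma}\label{transfer}
Assume $\fa_\kappa(\PP)$ and $|\PP|<\lambda$. Let $T$, $T_0$ and $T_1$ be $\lambda$-weakly homogeneous trees, possibly empty. If $\pr[T]\s\pr[T_0]\cup\pr[T_1]$, then this remains true after forcing with $\PP$.
\end{lemma}
\begin{proof}
Otherwise some $p$ forces that $\dot b$ is a branch through $T_{\dot x}$ and that $\dot x\notin\pr[T_0]\cup\pr[T_1]$. Take a filter $g\ni p$ that decides all values of $\dot b$ and meets the families given by Lemma~\ref{dichotomy} for $T_0$ and $T_1$. Then $x_g\in\pr[T]\setminus(\pr[T_0]\cup\pr[T_1])$, a contradiction.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main2}(2)]
By Lemma~\ref{FA}, $\fa_\kappa(\PP)$ holds and $\bH$ is the same in $V[G]$. Let $\lambda>2^\kappa$ be a cardinal with $\mathcal P(\PP)\in H_\lambda$. Choose $j$ as in Setup~\ref{setupj} with $j(\delta)>\lambda$ and ${}^\lambda M\s M$. Then $\fa_\kappa(\PP)$ holds in $M$, and $M[G]$ and $V[G]$ have the same subsets of $\kappa$. So we may work over $M$.

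Let $\mathfrak R$ be the structure with universe $\bR$ that has a predicate for $S:=c^{-1}[\bQ^\#]$ and a predicate for the set of branches of each tree on a finite power of $\bH$. Every relation definable in $\mathfrak R$ belongs to $\Delta(\kappa)$. For each formula $\varphi$, taken with a list of variables, use Corollary~\ref{inM} to fix a $\lambda$-weakly homogeneous tree $T_\varphi$ that projects to the relation defined by $\varphi$. Let $T_S$ be the tree chosen for $S$.

In $M[G]$ define a structure $\mathfrak R^*$ for the same language. Its universe is $\bR^{M[G]}$, the predicate for $S$ is interpreted as $S^*:=\pr[T_S]$, and the other predicates are interpreted by the same trees as before.

We show by induction on $\varphi$ that, in $M[G]$, the set $\pr[T_\varphi]$ is the relation defined by $\varphi$ in $\mathfrak R^*$. By Lemma~\ref{transfer}, two $\lambda$-weakly homogeneous trees with the same projection in $M$ have the same projection in $M[G]$. In view of Remark~\ref{closure}, this takes care of atomic formulas and of existential quantifiers. The lemma also preserves the equation $\pr[T_{\varphi\vee\psi}]=\pr[T_\varphi]\cup\pr[T_\psi]$, and the fact that $\pr[T_\varphi]$ and $\pr[T_{\neg\varphi}]$ cover all tuples. These last two sets stay disjoint by the absoluteness of well-foundedness. This completes the induction. Since membership in $\pr[T_\varphi]$ is absolute for tuples in $M$, we conclude that $\mathfrak R\prec\mathfrak R^*$.

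Each subset of $\bH$ has the form $\bigcup_nx(n)$, so the tree predicates suffice to interpret second-order logic over $\langle\bH,\in\rangle$. In particular, the relations $c(x)\in c(y)$ and $c(x)=c(y)$ are defined by the same formulas in $\mathfrak R$ and in $\mathfrak R^*$. Writing $\bQ^*$ for $(H_{\kappa^+})^{V[G]}$, we obtain
$$\langle\bQ,\in,\bQ^\#\rangle\prec\langle\bQ^*,\in,c``S^*\rangle.$$
Being the sharp is a first-order property of these structures, so $c``S^*=(\bQ^*)^\#$. Hence $\bQ^\#\s(\bQ^*)^\#$.

Finally, map the Silver indiscernibles of $L(\bQ)$ to those of $L(\bQ^*)$ in increasing order, send $\bQ$ to $\bQ^*$, and fix each member of $\bQ$. This assignment preserves all formulas, and every element of $L(\bQ)$ is definable from its domain. It therefore extends to an elementary embedding $L(\bQ)\to L(\bQ^*)$.
\end{proof}

\subsection{The hypotheses}

\begin{remark}\label{optimal}
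Main Theorem~\ref{main1} fails if ``$\kappa$-supercompact'' is replaced by ``${<}\kappa$-supercompact'', even when this is assumed of every $\kappa_n$. Let $B\s\kappa$ code $\bH$ and $\vU$. The model $L[B]$ has the same $\bH$, so all ${<}\kappa$-supercompact cardinals below $\kappa$ keep this property there. But $L[B]$ is its own $\LP$ and satisfies the Axiom of Choice. So its $\LP$ contains a set without the $\UBP$ and a set without the $\kappa$-$\psp$; see \cite{DIL} and \cite[\S2.3]{DPT}.
\end{remark}

The axiom $I_0(\kappa)$ does not supply the hypothesis of Main Theorem~\ref{main1} directly, but a reflection argument bridges the gap.

\begin{cor}\label{I0}
Assume $I_0(\kappa)$. For every sequence $\vU$ of normal measures on cardinals $\kappa_0<\kappa_1<\cdots$ with limit $\kappa$, every subset of $\prod_n\kappa_n$ in $L(V_{\kappa+1})$ is completely $\vU$-Ramsey, and hence has the $\UBP$.
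\end{cor}
\begin{proof}
Let $A$ be such a set. By Cramer's inverse limit reflection \cite{Cra}, there are an ordinal $\alpha$ with $A\in L_\alpha(V_{\kappa+1})$, ordinals $\bar\kappa,\bar\alpha<\kappa$, and an elementary embedding
$$J\colon L_{\bar\alpha}(V_{\bar\kappa+1})\to L_\alpha(V_{\kappa+1})\qquad\text{with $J(\bar\kappa)=\kappa$.}$$
Here $\bar\kappa$ is the supremum of an increasing $\omega$-sequence of critical points of elementary embeddings $V_\kappa\to V_\kappa$. These critical points are supercompact in $V_\kappa$, so Main Theorem~\ref{main1} applies to $\bar\kappa$. Thus $L_{\bar\alpha}(V_{\bar\kappa+1})$ satisfies the first-order statement that, for every sequence of normal measures on cardinals converging to $\bar\kappa$, all subsets of the corresponding product are completely Ramsey. Now apply $J$.
\end{proof}

Two natural strengthenings are left open. The proof of Theorem~\ref{representation} needs the structures $\fA_k$ to be full, and strong compactness does not provide this.

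\begin{question}
Does Main Theorem~\ref{main1} hold when $\delta$ is only strongly compact?
\end{question}

An embedding as in Main Theorem~\ref{main2}(2) can exist only if the forcing leaves $\bH$ unchanged. We do not know whether this necessary condition is sufficient.

\begin{question}
Does Main Theorem~\ref{main2}(2) hold for every poset that adds no bounded subsets of $\kappa$?
\end{question}

\end{document}
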